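\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exm}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}{\operatorname{scal}}

\begin{document}

\title{Almost nonnegative Ricci curvature, Kodaira dimension and four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic four-manifold with almost nonnegative Ricci curvature has nonpositive Kodaira dimension, and that the Betti numbers of a minimal symplectic four-manifold are bounded in terms of a lower Ricci curvature bound and the diameter. The metrics are arbitrary and may collapse. We also determine, up to homeomorphism, the simply connected four-manifolds with almost nonnegative Ricci curvature. A key step is that $K3\,\sharp\,(S^2\times S^2)$ is almost Ricci-flat.
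\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Liu \cite{Liu} and Ohta--Ono \cite{OO}, a closed symplectic four-manifold with a metric of positive scalar curvature is rational or ruled. At the other extreme, LeBrun showed that a complex surface of general type has negative Yamabe invariant \cite{LeB96,LeB99}. The Yamabe invariant does not separate the two remaining Kodaira dimensions, $0$ and $1$. It vanishes for both, and minimal elliptic surfaces even collapse with bounded Ricci curvature \cite{LeB99}. Our main result is that Ricci curvature, measured against the diameter, does separate them.

\begin{thm}\label{main}
There is a universal constant $\eps_0>0$ with the following property. If a closed symplectic four-manifold $M$ carries a Riemannian metric $g$ with
\[
\Ric(g)\,\diam(g)^2\geq-\eps_0,
\]
then the Kodaira dimension of $M$ is $0$ or $-\infty$.
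\end{thm}

No relation between $g$ and the symplectic form is assumed, and there is no bound on the volume or on the full curvature tensor. All manifolds are smooth and connected. We say that $M$ has \emph{almost nonnegative Ricci curvature} if for every $\eps>0$ it has a metric with $\Ric\cdot\diam^2\geq-\eps$. It is \emph{almost Ricci-flat} if one can achieve $|\Ric|\cdot\diam^2\leq\eps$. Kodaira dimension is recalled in Appendix \ref{app}.

For K\"ahler surfaces, Theorem \ref{main} gives a classification with two families left over.

\begin{cor}\label{kahler}
Let $M$ be a compact complex surface of K\"ahler type, other than a nontrivial blow-up of a $K3$ or Enriques surface. The underlying smooth manifold has almost nonnegative Ricci curvature if and only if $M$ is rational, birationally ruled over an elliptic curve, or minimal of Kodaira dimension $0$.
\end{cor}

We have not been able to decide the two excluded families.

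\begin{exm}
The Dolgachev surfaces are simply connected elliptic surfaces of Kodaira dimension $1$. They are homeomorphic to $\CP^2\,\sharp\,9\overline{\CP}{}^2$, which has a metric of positive Ricci curvature \cite{SY}. By Theorem \ref{main}, none of them has almost nonnegative Ricci curvature. They are not spin and their Yamabe invariant is zero, so none of the obstructions listed below applies to them.
\end{exm}

For a closed $n$-manifold $M$ with almost nonnegative Ricci curvature, the following restrictions are known.
\begin{itemize}
\item $\pi_1(M)$ is virtually nilpotent \cite{KW}.
\item $b_1(M)\leq n$ \cite{Gal,Gro}, and equality forces $M$ to be diffeomorphic to a torus \cite{CC,Col}.
\item The Yamabe invariant of $M$ is nonnegative, by Bishop's volume estimate.
\item If $M$ is spin, then $\widehat A(M)$ is bounded in terms of $n$ \cite{Gal,Gro}.
\item If $\pi_1(M)$ is infinite, then $\widehat A(M)=0$ when $M$ is spin, and the Todd genus vanishes when the metrics are K\"ahler. These results of Chen, Ge and Han \cite{CGH} are the starting point of this paper.
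\end{itemize}
Stronger conclusions have required additional hypotheses, such as a volume bound \cite{KL} or further curvature bounds \cite{Cai,CGH}. In particular, the examples of Sha--Yang \cite{SY} and Anderson \cite{And} show that a lower Ricci bound and an upper diameter bound do not control the second Betti number. Our next result shows that they do control $b_+$ when a Seiberg--Witten invariant is nonzero.

\begin{thm}\label{basic}
Let $M$ be a closed oriented four-manifold with $b_+\geq2$ and a nonzero Seiberg--Witten invariant. Suppose that $M$ has a metric with $\Ric\cdot\diam^2\geq-\Lambda$.
\begin{enumerate}[(i)]
\item $b_+(M)\leq C(\Lambda)$.
\item If $\Lambda\leq\eps_0$, then $b_+(M)\leq3$, and every basic class of nonnegative square is torsion.
\end{enumerate}
\end{thm}

\begin{cor}\label{betti}
Let $M$ be a closed symplectic four-manifold.
\begin{enumerate}[(i)]
\item If $M$ is minimal and has a metric with $\Ric\cdot\diam^2\geq-\Lambda$, then the sum of its Betti numbers is at most $C(\Lambda)$.
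\item If $M$ has almost nonnegative Ricci curvature and infinite fundamental group, then its Todd genus vanishes.
\end{enumerate}
\end{cor}

Minimality is needed in (i), since all blow-ups of $\CP^2$ have metrics of positive Ricci curvature \cite{SY}. Part (ii) removes, in real dimension four, the assumption in \cite[Theorem 1.1]{CGH} that the metrics are K\"ahler.

\begin{exm}
Knot surgery on a $K3$ surface, along a knot with nontrivial Alexander polynomial, gives a manifold homeomorphic to $K3$ with a nonzero basic class of square zero \cite{FS}. By Theorem \ref{basic}, none of these exotic $K3$ surfaces has almost nonnegative Ricci curvature.
\end{exm}

We now turn to existence. Kapovitch and Lott \cite{KL} proved that a closed spin four-manifold with $\widehat A\neq0$ is diffeomorphic to $K3$ if it is almost Ricci-flat with $\vol/\diam^4$ bounded below. This rigidity fails without the volume bound.

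\begin{thm}\label{flat}
For every $k\geq0$, the manifold $K3\,\sharp\,k(S^2\times S^2)$ is almost Ricci-flat.
\end{thm}

For $k\geq1$ these manifolds have no metric of nonnegative scalar curvature \cite{Hit}. They are exactly the examples needed to complete the topological classification.

\begin{thm}\label{class}
\begin{enumerate}[(i)]
\item A closed simply connected four-manifold is homeomorphic to one with almost nonnegative Ricci curvature if and only if it is not spin or its signature satisfies $|\sigma|\leq16$.
\item A closed spin four-manifold with $\widehat A\neq0$ is homeomorphic to one with almost nonnegative Ricci curvature if and only if it is homeomorphic to $K3\,\sharp\,k(S^2\times S^2)$ for some $k\geq0$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{main} combines the Bochner technique \cite{Ber} with the Seiberg--Witten equations. For small harmonic perturbations, their solutions give almost parallel spinors. The inner product of two such spinors is an almost parallel section of a line bundle whose curvature is small in $L^2$. The main analytic step, Lemma \ref{gap}, shows that a nontrivial line bundle admits no such section of definite size. Hence the two spinors are almost orthogonal, and a bundle of rank two has too little room for all the spinors that a positive Kodaira dimension provides.

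The a priori estimate for the equations is due to Witten \cite{Wit}, and our treatment of exceptional classes follows LeBrun \cite{LeB96,LeB99}. The proof of Theorem \ref{flat} adapts Anderson's idea \cite{And} of inserting gravitational instantons along a short circle. Foscolo \cite{Fos} used Taub--NUT spaces of one orientation to collapse hyperk\"ahler metrics on $K3$, whereas we use both orientations.

\section{Proof of Theorem \ref{main}, Theorem \ref{basic} and Corollary \ref{betti}}\label{sec2}

Throughout this section $(M,g)$ is a closed oriented four-manifold, scaled so that
\[
\diam(g)=1,\qquad \Ric(g)\geq-\eps,\qquad 0<\eps\leq\Lambda .
\]
The letter $C$ denotes constants depending only on $\Lambda$. We take $\Lambda=1$ except in the proof of Theorem \ref{basic}(i). The norms $\|\cdot\|_p$ and the $L^2$ inner product $(\cdot,\cdot)$ refer to the probability measure $dV/\vol(M)$, and $\Delta$ is the nonpositive Laplacian on functions.

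We first collect some standard estimates.

\begin{lem}\label{std}
\begin{enumerate}[(i)]
\item We have $\vol(M)\leq C$. Every Lipschitz function $f$, with mean value $\bar f$, satisfies
\[
\|f-\bar f\|_4\leq C\|\nabla f\|_2,\qquad \max f-\min f\leq C\|\nabla f\|_8 .
\]
\item Let $V$ be a Euclidean or Hermitian bundle of rank $r\leq3$ with a metric connection. If $\nabla^*\nabla u=\lambda u$ with $\lambda\leq1$, then $\|u\|_\infty\leq C\|u\|_2$.
\item The number $N(\lambda)$ of eigenvalues of $\nabla^*\nabla$ on $V$ in $[0,\lambda]$ is bounded in terms of $\lambda$ and $\Lambda$. There is $\lambda_0=\lambda_0(\Lambda)>0$ with $N(\lambda_0)\leq r$.
\end{enumerate}
\end{lem}

\begin{proof}
The volume bound is Bishop's. For the Sobolev inequality and for (ii), see \cite{Ber,Gal}. By Bishop--Gromov, a ball of radius $\rho\leq1$ has measure at least $\rho^4/C$. By the Poincar\'e inequality on balls \cite{Bus}, the averages of $f$ over concentric balls of radii $\rho$ and $\rho/2$ therefore differ by at most $C\rho^{1/2}\|\nabla f\|_8$. Summing over dyadic radii gives the oscillation bound.

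For (iii), let $Z(\tau)$ be the heat trace on functions. Kato's inequality gives $N(\lambda)\leq re^{\lambda\tau}Z(\tau)$, and $Z$ is at most the heat trace of a round sphere whose radius depends only on $\Lambda$; see \cite{Ber,BBG}. This bounds $N(\lambda)$. Choosing first $\tau$ large and then $\lambda_0$ small, we get $e^{\lambda_0\tau}Z(\tau)<4/3$, hence $N(\lambda_0)<r+1$.
\end{proof}

The next lemma is a spectral gap for nontrivial line bundles. In dimension four the $L^2$ norm of curvature is critical for the Sobolev inequality. As in the argument of Brezis--Kato \cite{BK}, its smallness allows two steps of iteration, which is all we need.

\begin{lem}\label{gap}
There is a universal $\delta>0$ with the following property. Let $L$ be a topologically nontrivial Hermitian line bundle on $M$, with a unitary connection $A$ such that $\|F_A\|_2\leq\delta$. Then every Lipschitz section $v$ of $L$ with $|v|\leq1$ satisfies
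\[
\|v\|_2\leq\delta^{-1}\big(\|\nabla_Av\|_2+\|F_A\|_2\big).
\]
\end{lem}

\begin{proof}
The constants $C$ in this proof do not depend on $\delta\leq1$. We first regularize the connection. Write $F_A=i\varphi$, and let $a$ be the real $1$-form solving
\[
(dd^*+d^*d+1)a=-d^*\varphi .
\]
Applying $d^*$ shows that $d^*a=0$. Pairing with $a$ gives $\|da\|_2^2+\|a\|_2^2=-(\varphi,da)$, so both $\|da\|_2$ and $\|a\|_2$ are at most $\|F_A\|_2$. Bochner's formula gives $\|\nabla a\|_2^2\leq\|da\|_2^2+\|a\|_2^2$, and hence $\|a\|_4\leq C\delta$ by Lemma \ref{std}(i). The connection $B=A+ia$ has curvature $i\psi$, where
\[
\psi=\varphi+da,\qquad\|\psi\|_2\leq2\delta,\qquad d^*\psi=-a .
\]
Since $\|\nabla_Bv\|_2\leq\|\nabla_Av\|_2+\|F_A\|_2$, it suffices to show that the first eigenvalue $\lambda$ of $\nabla_B^*\nabla_B$ exceeds $\delta^2$.

Suppose that $\lambda\leq\delta^2$, and let $u$ be an eigensection with $\|u\|_2=1$. Then $|u|\leq C$ by Lemma \ref{std}(ii). Put $\xi=\nabla_Bu$ and $f=|\xi|$, so that $\|f\|_2\leq\delta$. Commuting derivatives in an orthonormal frame, we get
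\[
(\nabla^*\nabla\xi)_j=\lambda\xi_j-\sum_k\Ric_{jk}\xi_k-2i\sum_k\psi_{kj}\xi_k+i(d^*\psi)_j\,u .
\]
Only the lower bound on the Ricci curvature is needed to deduce that
\begin{equation}\label{boch}
\tfrac12\Delta f^2\geq|\nabla\xi|^2-(2+C|\psi|)f^2-C|a|f .
\end{equation}
Integrating \eqref{boch} and using H\"older's inequality gives
\[
\|\nabla\xi\|_2^2\leq C\delta^2+C\delta\|f\|_4^2 .
\]
By the Sobolev and Kato inequalities, $\|f\|_4\leq\delta+C\|\nabla\xi\|_2$. For small $\delta$ it follows that $\|f\|_4\leq C\delta$.

Next we multiply \eqref{boch} by $f^2$ and integrate:
\[
\tfrac12\|\nabla f^2\|_2^2\leq2\|f\|_4^4+C\|\psi\|_2\|f^2\|_4^2+C\|a\|_4\|f\|_4^3\leq C\delta^4+C\delta\|f^2\|_4^2 .
\]
Since $\|f^2\|_4\leq\|f\|_4^2+C\|\nabla f^2\|_2$, for small $\delta$ we obtain $\|f\|_8\leq C\delta$.

Finally $|\nabla|u||\leq f$, so Lemma \ref{std}(i) shows that $|u|$ has oscillation at most $C\delta<1$. As $\max|u|\geq1$, the section $u$ has no zero. This contradicts the nontriviality of $L$.
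\end{proof}

We now consider the Seiberg--Witten equations \eqref{sw} for a spin$^c$ structure $\s$, with the notation of Appendix \ref{app}. The perturbation $\eta$ will always be a harmonic self-dual form.

\begin{lem}\label{apriori}
Let $(A,\Phi)$ solve \eqref{sw}, and put $t=\|\eta\|_2$.
\begin{enumerate}[(i)]
\item $\|q(\Phi)\|_2=\|\Phi\|_4^2\leq\eps+t$ and $\|\nabla\Phi\|_2^2\leq(\eps+t)\|\Phi\|_4^2$.
\item The harmonic part of $q(\Phi)$ is $h(\s)-\eta$. In particular, $\|h(\s)\|_2\leq\eps$ if $\eta=0$.
\item There is $t_0=t_0(\Lambda)>0$ such that $\|\nabla q(\Phi)\|_2^2\leq C(\eps+t)^3$ if $t\leq t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\scal\geq-4\eps$, formulas \eqref{weitz} and \eqref{sw} give
\begin{equation}\label{swb}
\tfrac12\Delta|\Phi|^2\geq|\nabla\Phi|^2+|\Phi|^4-(\eps+|\eta|)|\Phi|^2 .
\end{equation}
Integration yields $\|\nabla\Phi\|_2^2+\|\Phi\|_4^4\leq(\eps+t)\|\Phi\|_4^2$, which proves (i). Taking harmonic parts in the curvature equation proves (ii).

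For (iii), multiply \eqref{swb} by $f=|\Phi|^2$ and integrate. The Sobolev inequality gives
\[
\tfrac12\|\nabla f\|_2^2+\big\||\Phi|\nabla\Phi\big\|_2^2\leq\eps\|f\|_2^2+t\|f\|_4^2\leq(\eps+2t)\|f\|_2^2+Ct\|\nabla f\|_2^2 .
\]
For small $t$ the last term is absorbed on the left. Now use (i) and $|\nabla q(\Phi)|\leq C|\Phi||\nabla\Phi|$.
\end{proof}

Let $\omega$ be a harmonic self-dual form with $\|\omega\|_2=1$. We call $\s$ \emph{$\omega$-solvable} if $\|h(\s)\|_2\leq4\eps$ and \eqref{sw} has a solution $(A,\Phi)$ for $\eta=8\eps\omega$. In that case Lemma \ref{apriori} gives
\begin{equation}\label{size}
(q(\Phi),\omega)\leq-4\eps,\qquad\|q(\Phi)\|_2\leq9\eps .
\end{equation}
Thus $\Phi\neq0$, and we call $\Psi=\Phi/\|\Phi\|_4$ a \emph{normalized solution}. It satisfies
\begin{equation}\label{norm1}
\|q(\Psi)\|_2=1,\qquad(q(\Psi),\omega)\leq-\tfrac49 .
\end{equation}
Moreover,
\begin{equation}\label{norm2}
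\|F_A^+\|_2\leq C\eps,\qquad\|\nabla\Psi\|_2\leq3\sqrt\eps,\qquad\big\||\Psi|-1\big\|_4\leq C\sqrt\eps .
\end{equation}
The last estimate follows from the Sobolev inequality for $|\Psi|$, because $\|\Psi\|_4=1$.

We say that two spin$^c$ structures are \emph{separated} if they differ by a nontrivial line bundle $L$ with $c_1(L)^2\geq0$.

\begin{lem}\label{opp}
Let $\s_1,\s_2$ be separated. For $j=1,2$, suppose that $\s_j$ is $\omega_j$-solvable, with normalized solution $\Psi_j$. If $\eps$ is smaller than a universal constant, then
\[
\|q(\Psi_1)+q(\Psi_2)\|_2\leq C\sqrt\eps .
\]
\end{lem}

\begin{proof}
Write $\s_2=\s_1\otimes L$. The two spinor connections differ by a unitary connection $B$ on $L$, with $F_B=\frac12(F_{A_2}-F_{A_1})$. By \eqref{norm2}, $\|F_B^+\|_2\leq C\eps$. By Chern--Weil theory,
\[
\vol(M)\big(\|F_B^+\|_2^2-\|F_B^-\|_2^2\big)=4\pi^2c_1(L)^2\geq0 .
\]
Hence $\|F_B\|_2\leq C\eps$.

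Let $\widehat\Psi_j=\Psi_j/\max(1,|\Psi_j|)$. These sections are Lipschitz, with $|\widehat\Psi_j|\leq1$ and $|\nabla\widehat\Psi_j|\leq|\nabla\Psi_j|$ almost everywhere. By \eqref{norm2},
\[
\big\||\widehat\Psi_j|^2-1\big\|_2+\|q(\widehat\Psi_j)-q(\Psi_j)\|_2\leq C\sqrt\eps .
\]
The pointwise inner product $v=\langle\widehat\Psi_2,\widehat\Psi_1\rangle$ is a section of $L$ with $|v|\leq1$ and $\|\nabla_Bv\|_2\leq6\sqrt\eps$. Lemma \ref{gap} gives $\|v\|_2\leq C\sqrt\eps$. The conclusion follows from the identity \eqref{hopf} applied to $\widehat\Psi_1$ and $\widehat\Psi_2$.
\end{proof}

\begin{lem}\label{obs}
If $\eps$ is smaller than a universal constant, neither of the following can occur.
\begin{enumerate}[(a)]
\item There are separated structures $\s,\s'$ such that $\s$ is both $\omega$-solvable and $(-\omega)$-solvable, and $\s'$ is $\omega$-solvable or $(-\omega)$-solvable.
\item There are three pairwise separated structures, each of which is $\omega$-solvable or $(-\omega)$-solvable.
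\end{enumerate}
\end{lem}

\begin{proof}
In case (a), let $\Psi_+,\Psi_-,\Psi'$ be the normalized solutions. By Lemma \ref{opp}, both $q(\Psi_+)$ and $q(\Psi_-)$ lie within $C\sqrt\eps$ of $-q(\Psi')$ in $L^2$. But \eqref{norm1} gives $(q(\Psi_-)-q(\Psi_+),\omega)\geq8/9$.

In case (b), let $q_j=q(\Psi_j)$ for the three normalized solutions. Then
\[
2q_1=(q_1+q_2)+(q_1+q_3)-(q_2+q_3)
\]
has norm at most $C\sqrt\eps$, whereas $\|q_1\|_2=1$.
\end{proof}

Suppose that $b_+\geq2$ and $\s$ is basic. By Lemma \ref{exist}, the equations have a solution for every $\eta$. Taking $\eta=0$ gives $\|h(\s)\|_2\leq\eps$, so $\s$ is $\omega$-solvable for every $\omega$. Lemma \ref{obs}(a) therefore shows that, for small $\eps$,
\begin{equation}\label{nosep}
\text{no two basic spin$^c$ structures are separated.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M$ has positive Kodaira dimension. It is the blow-up of a minimal manifold $(M_0,\Omega_0)$ whose canonical class satisfies $K_0^2\geq0$ and $K_0\cdot[\Omega_0]>0$. In particular $K_0$ is not torsion.

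Let $E$ be the sum of the exceptional classes, with $E=0$ if $M=M_0$. As recalled in Appendix \ref{app}, there are symplectic forms $\Omega_\pm$ on $M$ with canonical classes $K_0\pm E$ and with $K_0\cdot[\Omega_\pm]>0$. Let $\s$ and $\s'$ be the canonical spin$^c$ structures of $\Omega_+$ and $-\Omega_-$. Then
\[
c_1(\s)=-K_0-E,\qquad c_1(\s')=K_0-E .
\]
They differ by a line bundle whose real Chern class is $K_0$, so they are separated. If $b_+\geq2$, both are basic by Lemma \ref{taubes}, contradicting \eqref{nosep}.

Now let $b_+=1$, and let $\omega$ be a harmonic self-dual form with $\|\omega\|_2=1$. The orthogonal complement of $[\omega]$ is negative definite, so $K_0\cdot[\omega]\neq0$. We choose the sign of $\omega$ so that $K_0\cdot[\omega]>0$. By the light cone lemma, $[\omega]$ and $[\Omega_\pm]$ then lie in the same component of the positive cone. After replacing $E$ by $-E$ and exchanging $\Omega_+$ with $\Omega_-$ if necessary, we may also assume that $E\cdot[\omega]\geq0$.

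Since $(K_0+E)\cdot[\omega]>0$, Lemmas \ref{exist} and \ref{taubes} give a solution for $\s$ with $\eta=0$. Hence $\|h(K_0+E)\|_2\leq\eps$. Both $h(K_0)$ and $h(E)$ are nonnegative multiples of $\omega$, so
\begin{equation}\label{small}
\|h(K_0)\|_2\leq\eps,\qquad\|h(E)\|_2\leq\eps .
\end{equation}
It follows that $0\leq K_0^2\leq C\eps^2\vol(M)<1$, that is, $K_0^2=0$.

Let $L$ be a line bundle with $c_1(L)=K_0$, and put $\s_j=\s\otimes L^j$ for $j=0,1,2$. These three structures are pairwise separated, and
\[
c_1(\s_j)=(2j-1)K_0-E,\qquad c_1(\s_j)^2=(K_0+E)^2=2\chi+3\sigma .
\]
By \eqref{small}, each of $\s_0,\s_1,\s_2,\s'$ has $\|h\|_2\leq4\eps$. For each of them, the perturbations $\pm8\eps\omega$ therefore lie in opposite chambers.

The exceptional classes are represented by spheres, so $E\cup y\cup y'=0$ for all $y,y'\in H^1(M;\Z)$. Also $b_1$ is even, because $M$ is almost complex and $b_+=1$. By Lemma \ref{wall}, the wall-crossing numbers satisfy
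\[
w(\s_j)=\pm(2j-1)^{b_1/2}\,w(\s).
\]

If $w(\s)=0$, the invariant of $\s$ is nonzero in both chambers. The invariant of $\s'$ is nonzero in at least one chamber, by Lemma \ref{taubes}. This contradicts Lemma \ref{obs}(a).

If $w(\s)\neq0$, each of $\s_0,\s_1,\s_2$ has a nonzero invariant in at least one chamber. This contradicts Lemma \ref{obs}(b). All smallness conditions on $\eps$ were universal, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basic}]
Let $\s$ be basic. Let $V_\lambda$ be the sum of the eigenspaces of $\nabla^*\nabla$ on $\Lambda^2_+$ with eigenvalue at most $\lambda$. If $\omega$ has norm one and is orthogonal to $V_\lambda$, then
\begin{equation}\label{high}
|(q(\Phi),\omega)|\leq\lambda^{-1/2}\|\nabla q(\Phi)\|_2 .
\end{equation}

For (i), we may assume that $\eps=\Lambda\geq1$. If $b_+>\dim V_\lambda+1$, there is a harmonic self-dual form $\omega$ of norm one that is orthogonal to both $V_\lambda$ and $h(\s)$. Solve \eqref{sw} with $\eta=t_0\omega$. Lemma \ref{apriori} and \eqref{high} give $t_0\leq C\lambda^{-1/2}$, which is false for a suitable $\lambda=\lambda(\Lambda)$. For this $\lambda$ we get $b_+\leq\dim V_\lambda+1$, which is bounded by Lemma \ref{std}(iii).

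For (ii), suppose that $b_+>3$. By Lemma \ref{std}(iii), we can choose $\omega$ orthogonal to $V_{\lambda_0}$. Solve \eqref{sw} with $\eta=8\eps\omega$. Then \eqref{size}, \eqref{high} and Lemma \ref{apriori}(iii) give $4\eps\leq C\eps^{3/2}$, which fails for small $\eps$.

Finally, the conjugate of a basic structure $\s$ is basic, and it differs from $\s$ by a line bundle with Chern class $-c_1(\s)$. So \eqref{nosep} gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
(i) The first Betti number is bounded in terms of $\Lambda$ by \cite{Gal,Gro}, and so is $b_+$ by Theorem \ref{basic} and Lemma \ref{taubes}. If the Kodaira dimension is $-\infty$, then $b_2\leq2$. Otherwise $0\leq K^2=4-4b_1+5b_+-b_-$, which bounds $b_-$.

(ii) We use the covering argument of \cite{CGH}. The group $\pi_1(M)$ is infinite, finitely generated and virtually nilpotent \cite{KW}, so $M$ has finite covers of arbitrarily large degree. Each cover is symplectic and has almost nonnegative Ricci curvature. It therefore has $b_1\leq4$ and, by Theorem \ref{basic}, $b_+\leq3$. Thus the Todd genus $(1-b_1+b_+)/2$ is bounded on these covers. Since it is multiplicative under finite coverings, it vanishes.
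\end{proof}

\section{Existence theorems and classification}

Our constructions rest on the following use of the Gibbons--Hawking ansatz \cite{GH}.

Let $B$ be a compact flat three-manifold with boundary, and let $p_1,\dots,p_r$ be interior points. Let $P$ be a principal circle bundle over $B\setminus\{p_1,\dots,p_r\}$ which has degree $\pm1$ on a small sphere around each $p_j$. Adding one point over each $p_j$ gives a smooth four-manifold $Y$, and near such a point the projection is modelled on the Hopf map $\R^4\to\R^3$.

Fix a connection form $\theta$ with period $2\pi$ which is the standard Hopf connection near each $p_j$. Fix a smooth function $u\geq0$ which equals $1/(2|x-p_j|)$ near $p_j$ and vanishes near $\partial B$. For $0<m\leq1$ put
\[
g_m=(1+mu)\,g_B+(1+mu)^{-1}m^2\theta^2 .
\]

\begin{lem}\label{nut}
The metric $g_m$ extends smoothly to $Y$. Its diameter is at most $C$ and $|\Ric(g_m)|\leq Cm$, where $C$ does not depend on $m$.
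\end{lem}

\begin{proof}
On a fixed ball around $p_j$ we have $d\theta=\pm*du$. There $g_m$ is exactly the Taub--NUT metric, which is smooth and Ricci-flat for either sign.

The complement of these balls is covered by finitely many flat charts in which $\theta=d\phi+\alpha$, where $\alpha$ is a fixed $1$-form on the base. In the local coordinate $\tau=m\phi$,
\[
g_m=(1+mu)\,g_B+(1+mu)^{-1}(d\tau+m\alpha)^2 .
\]
The coefficients do not depend on $\tau$ and are within $Cm$ of the Euclidean ones in $C^2$. This gives the curvature bound. The diameter bound holds because $\sqrt{1+u}$ is integrable along rays from $p_j$ and the fibres have length at most $2\pi m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
Fix a flat torus $T^3$ and disjoint closed balls $B_1,\dots,B_k\subset T^3$ whose union is disjoint from its image under $x\mapsto-x$. Let $S^1_m$ be the circle of length $2\pi m$, and consider the flat orbifold
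\[
(T^3\times S^1_m)/\{\pm1\}.
\]
It has $16$ singular points and contains each $B_l\times S^1_m$ isometrically.

We resolve it by the usual Kummer construction. For fixed $m$, choose small disjoint balls around the singular points. Glue in Eguchi--Hanson spaces of scale $\rho$, using a fixed cutoff on an annulus in each ball. On these annuli the two metrics differ by $O(\rho^4)$ in $C^2$. For small $\rho$ we obtain a metric on $K3$ with $|\Ric|\leq m$ and diameter bounded independently of $m$. It still contains the flat regions $B_l\times S^1_m$.

In each $B_l$ choose two interior points, and apply Lemma \ref{nut} with degrees $+1$ and $-1$. The total degree is zero, so we may take $P$ and $\theta$ to be trivial near $\partial B_l$. Near its boundary, the resulting manifold $(Y_l,g_m)$ is then isometric to $B_l\times S^1_m$. Replacing $B_l\times S^1_m$ by $Y_l$ for every $l$ gives a closed manifold $N$ with $|\Ric|\leq Cm$ and $\diam\leq C$.

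It remains to identify $N$. The preimage in $Y_l$ of the segment joining the two points is a $2$-sphere, and $Y_l$ is a tubular neighbourhood of this sphere with a collar attached. Its boundary is $S^2\times S^1$, so $Y_l\cong S^2\times D^2$. Thus $N$ is obtained from $K3$ by surgery on $k$ circles. Since $K3$ is simply connected, each surgery is a connected sum with one of the two $S^2$-bundles over $S^2$; see \cite[Section 5.2]{GS}. We therefore only need to show that $N$ is spin.

The spin structure of the Kummer surface comes from its complex structure and holomorphic volume form, which are constant on $B_l\times S^1_m$. Hence rotation of $S^1_m$ lifts to the spin structure over this region. The circle action on $Y_l$ has a fixed point with weights $(1,\pm1)$. The sum of these weights is even, so the action lifts to the unique spin structure of $Y_l$. Rotation of the second factor lifts to only one of the two spin structures on $S^2\times S^1$. So the spin structures agree along each $\partial Y_l$, and $N\cong K3\,\sharp\,k(S^2\times S^2)$.
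\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $M$ be a closed spin four-manifold with almost nonnegative Ricci curvature. We recall the Gromov--Gallot bound in this dimension. With the normalization of Section \ref{sec2}, a harmonic spinor satisfies $\|\nabla\Phi\|_2^2\leq\eps\|\Phi\|_2^2$. The half-spinor bundles have rank two, so for $\eps\leq\lambda_0$ Lemma \ref{std}(iii) and the min-max principle give $|\widehat A(M)|\leq2$. Equivalently, $|\sigma(M)|\leq16$. This proves the necessity in (i).

Suppose in addition that $\widehat A(M)\neq0$. Then $|\sigma(M)|=16$ by Rokhlin's theorem, and $\pi_1(M)$ is finite by \cite[Theorem 1.2]{CGH}. The universal cover also has almost nonnegative Ricci curvature, and its signature is $|\pi_1(M)|\,\sigma(M)$. Hence $M$ is simply connected.

Orient $M$ so that $\sigma=-16$. Donaldson's theorems \cite{Don} give $b_+\geq3$, so $M$ has the intersection form of $K3\,\sharp\,k(S^2\times S^2)$ with $k=b_+-3$. By Freedman's theorem \cite{Fre}, the two manifolds are homeomorphic. The conditions of being spin and of having nonzero signature are invariant under homeomorphisms. Together with Theorem \ref{flat}, this proves (ii).

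The same identification proves the sufficiency in (i) for spin manifolds with $|\sigma|=16$. In the remaining cases, the theorems of Donaldson and Freedman show that $M$ is homeomorphic to $S^4$, to a connected sum of copies of $S^2\times S^2$, or to a connected sum of copies of $\CP^2$ and $\overline{\CP}{}^2$. All of these have metrics of positive Ricci curvature \cite{SY,Per}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kahler}]
Suppose that $M$ has almost nonnegative Ricci curvature. By Theorem \ref{main}, its Kodaira dimension is $-\infty$ or $0$. In the first case $M$ is birationally ruled over a curve, which has genus at most one because $\pi_1(M)$ is virtually nilpotent \cite{KW}.

In the second case the minimal model is a $K3$ surface, an Enriques surface, a torus or a bielliptic surface. For the first two, $M$ is minimal by hypothesis. For the last two, a finite cover of $M$ has $b_1=4$ and is therefore diffeomorphic to $T^4$ \cite{CC,Col}. Then $\chi(M)=0$, so $M$ is again minimal.

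Conversely, rational surfaces have metrics of positive Ricci curvature \cite{SY}, and minimal K\"ahler surfaces of Kodaira dimension $0$ have Ricci-flat metrics \cite{Yau}.

A surface that is birationally ruled over an elliptic curve is diffeomorphic to some $\mathbb P(\mathcal O\oplus L)$ blown up at $r\geq0$ distinct points of the zero section. The fibrewise circle action lifts to the blow-up. It is free away from two fixed tori and $r$ isolated fixed points, and its orbit space is $T^2\times[0,3]$. We may assume that the isolated fixed points lie over the interior of $B=T^2\times[1,2]$, and we use the metric of Lemma \ref{nut} there. Choose $\theta$ so that near each end of $B$ it is pulled back from $T^2$, with curvature a constant multiple $\beta$ of the area form.

Over $T^2\times[0,1]$, continue the metric by
\[
g_{T^2}+dt^2+a(t)^2\theta^2,\qquad a(t)=m\,a_0(t/m).
\]
Here $a_0$ is a fixed smooth concave function that equals $\sin t$ near $0$ and equals $1$ for large $t$. This closes up smoothly along the fixed torus. The Ricci eigenvalues are $-a''/a$, $-a''/a+\beta^2a^2/2$ and $-\beta^2a^2/2$, all of which are at least $-Cm^2$. Treating the other end in the same way, we get metrics with $\Ric\geq-Cm$ and $\diam\leq C$.
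\end{proof}

\appendix
\section{Some basic facts on Kodaira dimension and Seiberg--Witten invariants}\label{app}

Every closed symplectic four-manifold $M$ is a symplectic blow-up of a minimal one, $(M_0,\Omega_0)$. Let $K_0$ be the canonical class of $M_0$. The Kodaira dimension of $M$ is
\[
\kappa(M)=\begin{cases}
-\infty&\text{if }K_0^2<0\text{ or }K_0\cdot[\Omega_0]<0,\\
0&\text{if }K_0^2=0\text{ and }K_0\cdot[\Omega_0]=0,\\
1&\text{if }K_0^2=0\text{ and }K_0\cdot[\Omega_0]>0,\\
2&\text{if }K_0^2>0\text{ and }K_0\cdot[\Omega_0]>0.
\end{cases}
\]
These cases are exhaustive, and for K\"ahler surfaces $\kappa$ agrees with the holomorphic Kodaira dimension \cite{Li}. One has $\kappa=-\infty$ exactly when $M$ is rational or a blow-up of a ruled manifold \cite{Liu}.

The canonical class of $M$ is $K_0+E$, where $E$ is the sum of the exceptional classes. Complex conjugation on the summands $\overline{\CP}{}^2$ gives an orientation-preserving diffeomorphism of $M$ which fixes $H^2(M_0)$ and sends $E$ to $-E$. Pulling back the symplectic form by it gives a symplectic form with canonical class $K_0-E$.

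Now let $(M,g)$ be a closed oriented Riemannian four-manifold with a spin$^c$ structure $\s$. Let $A$ be a unitary connection on the determinant line bundle, whose Chern class is $c_1(\s)$. There is a natural quadratic map $q:S^+\to\Lambda^2_+$ with $|q(\Phi)|=|\Phi|^2$, and a universal constant $c>0$, such that $\varphi_A=c\,iF_A$ satisfies
\begin{equation}\label{weitz}
\langle D_A^*D_A\Phi,\Phi\rangle=\langle\nabla^*\nabla\Phi,\Phi\rangle+\tfrac14\scal|\Phi|^2+\langle\varphi_A^+,q(\Phi)\rangle .
\end{equation}
On each fibre $q$ is the Hopf map $\mathbb C^2\to\R^3$. For $\Phi\in S^+$ and $\Phi'\in S^+\otimes L$, it follows that
\begin{equation}\label{hopf}
|q(\Phi)+q(\Phi')|^2=\big(|\Phi|^2-|\Phi'|^2\big)^2+4|\langle\Phi',\Phi\rangle|^2 .
\end{equation}
The Seiberg--Witten equations, perturbed by a self-dual form $\eta$, are
\begin{equation}\label{sw}
D_A\Phi=0,\qquad\varphi_A^+=q(\Phi)+\eta .
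\end{equation}

For $x\in H^2(M;\R)$, let $h(x)$ be the self-dual part of the harmonic representative of $2\pi c\,x$. We write $h(\s)=h(c_1(\s))$; this is the harmonic part of $\varphi_A^+$.

When $b_+\geq2$, each $\s$ has a Seiberg--Witten invariant. If it is nonzero, then $\s$ and $c_1(\s)$ are called \emph{basic}. When $b_+=1$, let $\omega$ span the harmonic self-dual forms. The perturbations with $(\eta-h(\s),\omega)\neq0$ form two \emph{chambers}, and there is one invariant for each chamber.

\begin{lem}[\cite{Wit,Mor}]\label{exist}
If $b_+\geq2$ and $\s$ is basic, then \eqref{sw} has a solution for every $g$ and every $\eta$, and the conjugate of $\s$ is basic. If $b_+=1$ and the invariant of $\s$ in a chamber is nonzero, then \eqref{sw} has a solution for every $\eta$ in that chamber.
\end{lem}

\begin{lem}[Taubes \cite{Tau}; see also \cite{LL,Liu,OO}]\label{taubes}
Let $\Omega$ be a symplectic form inducing the orientation, with canonical class $K$. Let $\s$ be its canonical spin$^c$ structure, so that $c_1(\s)=-K$ and $K^2=2\chi+3\sigma$.
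\begin{enumerate}[(i)]
\item If $b_+\geq2$, then $\s$ is basic.
\item If $b_+=1$, then the invariant of $\s$ is $\pm1$ in one of the two chambers. This chamber contains $\eta=0$ whenever $K\cdot[\omega]>0$, where $[\omega]$ is chosen in the same component of $\{x:x^2>0\}$ as $[\Omega]$.
\end{enumerate}
\end{lem}

\begin{lem}[Li--Liu \cite{LL}]\label{wall}
Suppose that $b_+=1$, that $b_1$ is even and that $c_1(\s)^2=2\chi+3\sigma$. Let $y_1,\dots,y_{b_1}$ be a basis of $H^1(M;\Z)$. The invariants of $\s$ in the two chambers differ by
\[
w(\s)=\pm\operatorname{Pf}\Big(\tfrac12\big\langle c_1(\s)\cup y_a\cup y_b,[M]\big\rangle\Big)_{a,b},
\]
where the Pfaffian is understood to be $1$ if $b_1=0$.
\end{lem}

\end{document}
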